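\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\gd}{\delta}
\newcommand{\gl}{\lambda}
\newcommand{\gL}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\bz}{\bar z}
\newcommand{\bw}{\bar w}
\newcommand{\jp}{\langle p\rangle}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
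\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Interior estimates for twisted Monge-Amp\`ere equations]{Interior estimates for twisted Monge-Amp\`ere equations without uniform ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove interior estimates of all orders for the real and complex, elliptic and parabolic twisted Monge-Amp\`ere equations, assuming only that the solution lies between two quadratic saddles. This removes the Hessian bounds from the Evans-Krylov estimate of Streets and Warren, and gives a Liouville theorem. The main tool is an envelope over analytic discs, which takes the place of a complex Legendre transformation. For the real elliptic equation, and for the usual complex Monge-Amp\`ere equation, we also obtain Pogorelov type estimates with no growth hypothesis.
\end{abstract}

\maketitle

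\section{Introduction}
\subsection{Statement of Main Estimates}

Fix integers $k,l\geq 0$ and let $n=k+l$. For a smooth real function $u$ of $(x,y)\in\R^k\times\R^l$, or of $p=(z,w)\in\C^k\times\C^l$, set
\[
g_+=(u_{x_ix_j}),\quad g_-=(-u_{y_iy_j}),\qquad\text{respectively}\qquad g_+=(u_{z_i\bz_j}),\quad g_-=(-u_{w_i\bw_j}).
\]
We call $u$ \emph{admissible} if $g=g_+\oplus g_-$ is positive definite. The \emph{twisted Monge-Amp\`ere equation} is
\begin{align}\label{elliptic}
F(u):=\log\det g_+-\log\det g_-=0,
\end{align}
and the \emph{parabolic twisted Monge-Amp\`ere equation} is
\begin{align}\label{parabolic}
u_t=F(u).
\end{align}
Each has a real and a complex form, so there are four equations. By a solution we always mean a smooth admissible solution. The complex form of (\ref{parabolic}) describes pluriclosed flow locally on generalized K\"ahler manifolds with commuting complex structures.

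The operator $F$ is the sum of a concave and a convex function of the Hessian, so it lies outside the classical Evans-Krylov theory. Streets and Warren \cite[Theorem 1.1]{SW} proved an interior $C^{2,\alpha}$ estimate for all four equations under the pointwise hypothesis $\gl\leq g\leq\gL$. Their argument also uses a bound on the mixed second derivatives, which $g$ does not control (see Theorem \ref{EK}). Collins \cite{Col} extended the real elliptic case to a larger class of uniformly elliptic equations. Without uniform ellipticity, Jordan \cite{Jor} recently proved a Pogorelov type estimate for the real elliptic equation, on compact sublevel sets of $u-y\cdot u_y$. On compact manifolds, Streets \cite{St} showed that a lower bound for the metric along pluriclosed flow implies an upper bound, with a constant depending on the initial data. We know of no earlier interior estimate for the complex equations with general $k,l$ which does not assume uniform ellipticity.

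Our main theorem assumes no bound on any derivative of $u$. Let $D_R=\{|z|<R\}\times\{|w|<R\}$. In the real cases read $(x,y)$ for $(z,w)$, and in the elliptic cases ignore $t$.

\begin{thm}\label{main}
Given $k,l$ and $0<\gl\leq\gL$ there is $R=R(n,\gl,\gL)$ with the following property. Let $u$ solve any one of the four equations on $\overline{D_R}\times[0,1]$, and suppose that
\begin{align}\label{trap}
\gl|z|^2-\gL(1+|w|^2)\ \leq\ u\ \leq\ \gL(1+|z|^2)-\gl|w|^2 .
\end{align}
Then $g\geq c(n,\gl,\gL)>0$ on $D_1\times[\frac12,1]$, and for every $j$,
\[
\|u\|_{C^j(D_1\times[\frac12,1])}\leq C(n,\gl,\gL,j).
\]
\end{thm}

After rescaling, (\ref{trap}) is a zeroth order form of the Streets-Warren hypothesis, imposed at a single point. Conversely, by Taylor's theorem every solution satisfies (\ref{trap}) at small scales around any given point, once we subtract a quadratic polynomial for which $g=0$. Some nondegeneracy must be assumed: for $k\geq2$ and $l\geq1$, a $C^{1,1}$ bound alone does not give a $C^{2,\alpha}$ estimate (Remark \ref{example}).

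Along the way we show that the upper bound in the Streets-Warren hypothesis, and the bound on the mixed derivatives, can simply be deleted.

\begin{thm}\label{lower}
Let $u$ solve any one of the four equations on $\Omega\times(0,1]$, with $g\geq\gl>0$ and $|u|\leq M$. For $\Omega'\Subset\Omega$, $0<\tau<1$ and every $j$,
\[
\|u\|_{C^j(\Omega'\times[\tau,1])}\leq C\big(n,\gl,M,j,\tau,\dist(\Omega',\del\Omega)\big).
\]
\end{thm}

The main difficulty is to find barriers for the linearized operator. For the Monge-Amp\`ere equation one compares $u$ with $(1-m)u+m\psi$, for a fixed function $\psi$ and small $m$, and uses concavity. For the real twisted equation one can take this average after a partial Legendre transformation. No such transformation is available for plurisubharmonic functions, but the average still has an analogue: it is an envelope over analytic discs in the $w$ variables. The Wiener-Masani factorization shows that this envelope satisfies the differential inequality we need.

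\subsection{Rigidity and Pogorelov Type Estimates}

Rescaling Theorem \ref{main} gives a Liouville theorem.

\begin{cor}\label{liouville}
Let $u$ solve the real or complex form of (\ref{parabolic}) on the whole space for $t\leq0$, and suppose that for some $0<\gl\leq\gL$,
\[
\gl|z|^2-\gL(1+|w|^2+|t|)\leq u\leq\gL(1+|z|^2+|t|)-\gl|w|^2.
\]
Then $u$ is a quadratic polynomial in space plus a multiple of $t$. In particular, an entire solution of (\ref{elliptic}) satisfying (\ref{trap}) is a quadratic polynomial.
\end{cor}

For the complex elliptic equation with $l=0$ this is a question of Sz\'ekelyhidi, recently answered by Chu and Liu \cite{CL}. For that equation Hu and Sheng \cite{HS} obtain interior estimates and a Liouville theorem under a quadratic lower bound. We claim no novelty for Theorem \ref{main} or Corollary \ref{liouville} in that case.

One would like to replace the quadratic saddle in (\ref{trap}) by an arbitrary strict saddle, as in Pogorelov's estimate. We can do this in two cases. The first is the real elliptic equation.

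\begin{thm}\label{real}
Let $u$ solve the real form of (\ref{elliptic}).
\begin{enumerate}
\item Suppose $|u|\leq M$ on $D_2$, $u(0)=0$, $Du(0)=0$, and for some $\gd>0$,
\[
u(x,0)\geq\gd\ \text{ for }|x|=1,\qquad u(0,y)\leq-\gd\ \text{ for }|y|=1.
\]
Then there is $r=r(n,M,\gd)>0$ such that $g\geq c(n)\gd$ on $D_r$ and $\|u\|_{C^j(D_r)}\leq C(n,M,\gd,j)$.
\item If $u$ is defined on all of $\R^n$, then it is a quadratic polynomial.
\end{enumerate}
\end{thm}

Part (2) was proved under uniform ellipticity in \cite{SW} and under growth conditions in \cite{Jor}. It answers \cite[Question 1.4]{Jor} for constant right hand side, and is a short deduction from a theorem of Jost and Xin \cite{JX}. The second case is the complex elliptic equation with $l=0$.

\begin{thm}\label{pogorelov}
Let $\Omega\subset\C^n$ be a bounded domain and $0<\gamma\leq1$. Let $u\in C^\infty(\Omega)\cap C^{0,\gamma}(\overline\Omega)$ be plurisubharmonic, with $\det(u_{i\bar j})=1$ in $\Omega$ and $u=0$ on $\del\Omega$. Then for every $\gd>0$,
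\[
\sup_{\{u\leq-\gd\}}|D^2u|\leq C\big(n,\gamma,[u]_{C^{0,\gamma}},\diam\Omega,\gd\big).
\]
\end{thm}

Chen, Hu and Sheng \cite{CHS} proved an estimate of this kind, with an explicit constant depending on the $C^1$ norm. They assume in addition that $u_{is}u^{s\bar t}u_{\bar t\bar j}\leq\kappa u_{i\bar j}$ for some $\kappa$, which holds for convex $u$. For the complex twisted equation with general $k,l$, and for the parabolic equations, we do not know whether an arbitrary strict saddle suffices.

\subsection{Outline}

In \S\ref{bcksec} we reduce to the complex parabolic equation and collect the evolution equations and known estimates that we use. The envelope is constructed in \S\ref{discsec}. We prove Theorem \ref{lower} in \S\ref{lowersec}, and Theorem \ref{main} and its corollary in \S\ref{mainsec}. Theorems \ref{real} and \ref{pogorelov} are proved in \S\ref{pogsec}. An extension lemma is postponed to \S\ref{appsec}.

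\section{Background}\label{bcksec}
\subsection{Reductions}

Solutions of (\ref{elliptic}) are static solutions of (\ref{parabolic}). If $u$ solves the real form of (\ref{parabolic}), then $u(z+\bz,w+\bw,t)$ solves the complex form, with the same $g$. If $u$ also satisfies (\ref{trap}), then
\[
u(z+\bz,w+\bw,t)-2\gl\Real\sum z_i^2+2\gl\Real\sum w_i^2
\]
is a solution satisfying (\ref{trap}) on $D_{R/2}$ with constants $2\gl$ and $6\gL$. So it suffices to prove Theorems \ref{main} and \ref{lower} for the complex form of (\ref{parabolic}), which is the only equation considered until \S\ref{pogsec}.

The equation is invariant under the scaling $u\mapsto r^{-2}u(rp,r^2t)$. Moreover $-u$ is a solution with the roles of $z$ and $w$ exchanged, and this exchange preserves (\ref{trap}). We refer to it as \emph{symmetry}. We write
\[
\LL=g^{\bar ba}\del_a\del_{\bar b},\qquad \Box=\del_t-\LL,\qquad \jp=(1+|p|^2)^{1/2},
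\]
where $a,b$ run over all $n$ coordinates. Thus $\Box$ is the linearization of (\ref{parabolic}).

\subsection{Evolution Equations}

Set
\[
S=\sum_a|\delb u_a|_g^2,\qquad E=S+\sum_a|\del u_a|_g^2 .
\]
Then $S\geq\tr g$, so a bound on $S$ bounds $g$, and hence the whole complex Hessian. The first two inequalities below come from the subsolution property of the matrix $W$ of \cite{SW}. We include a short proof of that property.

\begin{lemma}\label{evol}
Along a solution, $\Box\tr g^{-1}\leq0$, $\Box S\leq0$ and $\Box|\del u|^2=-E$.
\begin{proof}
The last identity follows from $\Box u_a=0$. For constant $\xi\in\C^k$ and $\zeta\in\C^l$ let
\[
W=u_{\xi\bar\xi}+|u_{\xi\bw}+\zeta|_g^2 .
\]
Completing the square shows that for any constant $\eta\in\C^l$, with $X=(\xi,\eta)$,
\begin{align}\label{square}
W=u_{X\bar X}+2\Real\langle\zeta,\eta\rangle+|u_{X\bw}+\zeta|_g^2 .
\end{align}
Fix a point, choose $\eta$ so that $u_{X\bw}+\zeta=0$ there, and change coordinates linearly in each factor so that $g=I$ there. Differentiating the equation twice gives
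\[
\Box u_{X\bar X}=-\sum|u_{Xz_i\bz_j}|^2+\sum|u_{Xw_i\bw_j}|^2 .
\]
Since $u_{X\bw}+\zeta$ vanishes at the point,
\[
\Box|u_{X\bw}+\zeta|_g^2=-\sum_{a,j}\left(|u_{X\bw_ja}|^2+|u_{X\bw_j\bar a}|^2\right)\leq-\sum|u_{Xw_i\bw_j}|^2 .
\]
Hence $\Box W\leq0$. Taking $\xi=0$ and summing over a basis of $\zeta$ shows that $\tr g_-^{-1}$ is a subsolution. Taking $\zeta=0$ and summing over a basis of $\xi$ shows the same for $\sum_i|\delb u_{z_i}|_g^2$. Symmetry gives the remaining terms.
\end{proof}
\end{lemma}

\subsection{Known Estimates}

We use the Streets-Warren estimate in the following form. Their proof bounds $u_t$ and $u_{a\bar b}$ in $C^\alpha$, and Schauder theory gives the rest.

\begin{thm}[{\cite[Theorems 1.1 and 4.3]{SW}}]\label{EK}
The conclusion of Theorem \ref{lower} holds if in addition $|u_{a\bar b}|\leq\gL$ for all $a,b$, with $C$ depending also on $\gL$.
\end{thm}

We also need Wang's parabolic version of Savin's small perturbation theorem \cite{Sav}. Let $Q_r=\{|x|<r\}\times(-r^2,0]\subset\R^d\times\R$.

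\begin{thm}[\cite{Wang}]\label{perturb}
Let $\mathcal F(H,x,t)$ be a continuous function of a symmetric matrix $H$ and of $(x,t)\in Q_1$, nondecreasing in $H$, with $\mathcal F(0,x,t)=0$. Suppose that $\mathcal F$ is $C^2$ and uniformly elliptic on $\{|H|\leq\eps\}$. There is $\mu>0$ such that every solution of $v_t=\mathcal F(D^2v,x,t)$ on $Q_1$ with $|v|\leq\mu$ satisfies $|D^2v|\leq\eps$ on $Q_{1/2}$. The constant $\mu$ depends only on $d$, $\eps$, and the $C^2$ norm and ellipticity constants of $\mathcal F$ on $\{|H|\leq\eps\}$.
\end{thm}

\section{A Substitute for the Complex Legendre Transformation}\label{discsec}
\subsection{The Envelope}

Let $Z\subset\C^k$ and $B\subset\C^l$ be open balls, possibly of infinite radius. The following condition serves only to make Taylor expansions uniform. Its constants never enter our estimates.

\begin{defn}
A smooth function $v$ on $Z\times B\times[0,1]$ is \emph{tame} if:
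\begin{enumerate}
\item $v_t$, $v_{tt}$, $D_z^2v$ and $D_z^3v$ are bounded, and $-v_{w\bw}$ has a positive lower bound.
\item There is $\eps>0$ such that, whenever $\eta\in\C^l$ and $-v_{\eta\bar\eta}(z,w,t)\leq1$, the function $\zeta\mapsto v(z,w+\zeta\eta,t)$ is defined for complex $|\zeta|<\eps$ and has third derivatives bounded by $1/\eps$ there.
\end{enumerate}
\end{defn}

In this section $v$ and $\psi=\psi(w)$ are tame, $\psi\leq v$, and $v_{z\bz}$ has a positive lower bound. A \emph{disc} is a holomorphic map $f$ from the unit disc into a compact subset of $B$. It has boundary values almost everywhere on the unit circle $\T$, which we give normalized Lebesgue measure.

\begin{defn}
Given $0<m<1$, fix an arc $I\subset\T$ of measure $m$, and let
\[
J(z,f,t)=\int_{\T\setminus I}v(z,f,t)+\int_I\psi(f).
\]
The \emph{envelope} $U_m$ is the upper semicontinuous regularization of $(z,w,t)\mapsto\sup_{f(0)=w}J(z,f,t)$.
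\end{defn}

In the real case one would take the supremum of $(1-m)v(x,y_0)+m\psi(y_1)$ subject to $(1-m)y_0+my_1=y$, which averages the partial Legendre transforms of $v$ and $\psi$. Envelopes over discs are due to Poletsky \cite{Pol}, and this one is a form of complex interpolation \cite{CS}. Proposition \ref{disc} below is related to the convex envelope method of Alvarez, Lasry and Lions \cite{ALL}, and to Berman's theorem \cite{Ber} that relative K\"ahler-Ricci flows preserve positivity.

If $v-\psi\geq b(z)$ with $b$ continuous, then
\begin{align}\label{Ubounds}
v-m(v-\psi)\leq U_m\leq v-mb(z).
\end{align}
The first inequality comes from constant discs. The second holds because $v$ is plurisuperharmonic in $w$, so that $\int_\T v(z,f,t)\leq v(z,f(0),t)$.

\subsection{The Differential Inequality}

We recall the factorization theorem of Wiener and Masani \cite{WM}. Let $A$ be a bounded measurable function on $\T$ with values in Hermitian matrices, with $A\geq c>0$. Then $A=h^*h$ almost everywhere, where $h$ and $h^{-1}$ are bounded holomorphic matrix functions on the unit disc. Putting $\sigma=h^{-1}h(0)$ and $G=h(0)^*h(0)$, we get
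\begin{align}\label{WM}
\sigma(0)=\mathrm{Id},\qquad \sigma^*A\sigma=G\ \text{ a.e.},\qquad \log\det G=\int_\T\log\det A,\qquad G\geq c.
\end{align}
The last inequality holds since $\int_\T|\sigma\eta|^2\geq|\eta|^2$.

\begin{prop}\label{disc}
Suppose $-v_{w\bw}\geq c$ and $-\psi_{w\bw}\geq c$, where $c>0$. Let $\rho(w)\geq0$ be continuous, with $v+\rho$ plurisuperharmonic in $w$, and suppose that for constants $K_0$ and $K\geq0$,
\[
v_t-F(v)\leq K\rho,\qquad \log\det(-\psi_{w\bw})\leq K_0+K\rho .
\]
Let $\varphi$ be smooth, and let $U_m-\varphi$ have a local maximum relative to $\{t\leq t_0\}$ at $(z_0,w_0,t_0)$, where $t_0>0$ and $\rho(w_0)=0$. Then at this point $\varphi_{z\bz}>0$, and there is a Hermitian matrix $G$ with $G\geq c$ and $G\geq-\varphi_{w\bw}$ such that
\begin{align}\label{discineq}
\varphi_t\leq(1-m)\log\det\varphi_{z\bz}-\log\det G+m\big(k+K_0+K(v-\psi)\big).
\end{align}
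\begin{proof}
We may assume that $U_m=\varphi$ at the point. Choose $(z_j,w_j,t_j)\to(z_0,w_0,t_0)$ and discs $f_j$ with $f_j(0)=w_j$ such that $J_j:=J(z_j,f_j,t_j)\to U_m(z_0,w_0,t_0)$. As $v_t$ is bounded we may take $t_j=t_0$. Since $\psi\leq v$ and $v+\rho$ is plurisuperharmonic in $w$,
\[
J_j\leq v(z_j,w_j,t_0)+\rho(w_j)-\int_\T\rho(f_j).
\]
With (\ref{Ubounds}) this gives
\begin{align}\label{rhobound}
\limsup_j\int_\T\rho(f_j)\leq m(v-\psi)(z_0,w_0,t_0).
\end{align}

Below, all integrands are evaluated at $(z_j,f_j,t_0)$. Let $A_j$ be the Hermitian form $-v_{w\bw}$ on $\T\setminus I$ and $-\psi_{w\bw}$ on $I$. Let $\sigma_j,G_j$ be given by (\ref{WM}), and let $P_j=\int_{\T\setminus I}v_{z\bz}$. Concavity of $\log\det$ gives
\[
\int_{\T\setminus I}\log\det v_{z\bz}\leq(1-m)\log\det\frac{P_j}{1-m}\leq(1-m)\log\det P_j+km .
\]
Using the hypotheses and (\ref{WM}) we obtain
\begin{align}\label{vt}
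\int_{\T\setminus I}v_t\leq(1-m)\log\det P_j-\log\det G_j+m(k+K_0)+K\int_\T\rho(f_j).
\end{align}
In particular $\det G_j$ is bounded above. Since $G_j\geq c$, we may pass to a subsequence along which $G_j\to G\geq c$ and $P_j\to P>0$.

Fix $\eta\in\C^l$. Almost everywhere on $\T$, the vector $\sigma_j\eta$ has squared $A_j$-length $G_j(\eta,\bar\eta)$, which is bounded in $j$. By tameness and convexity of $B$, the map $f_j+\zeta\sigma_j\eta$ is therefore a disc for all small $\zeta$, independently of $j$. Its center is $w_j+\zeta\eta$, so for large $j$,
\[
J(z_j,f_j+\zeta\sigma_j\eta,t_0)\leq\varphi(z_j,w_j+\zeta\eta,t_0).
\]
Averaging over $|\zeta|=r$ gives
\[
J_j-r^2G_j(\eta,\bar\eta)\leq(\varphi+r^2\varphi_{\eta\bar\eta})(z_j,w_j,t_0)+O(r^3),
\]
with an error uniform in $j$. Letting $j\to\infty$ and then $r\to0$ shows that $-G\leq\varphi_{w\bw}$.

Now keep $f_j$ fixed. Varying $z$ in the same way gives $P\leq\varphi_{z\bz}$, and decreasing $t$ gives $\varphi_t\leq\liminf_j\int_{\T\setminus I}v_t$. The result follows from (\ref{vt}) and (\ref{rhobound}).
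\end{proof}
\end{prop}

\section{Estimates from a Lower Bound}\label{lowersec}

In this section $u$ is a solution on $\overline{D_3}\times[0,1]$ with $g\geq\gl$ and $|u|\leq M$, and constants depend only on $n,\gl,M$. We first find a modulus of continuity by the doubling method of Ishii and Lions \cite{IL}. That method gains little where $g_+$ is large, and there the factor $1-m$ in (\ref{discineq}) makes up for it.

\begin{lemma}\label{modulus}
For $t\in[\frac12,1]$ and $p,p'\in D_{1/2}$ with $|p-p'|\leq r\leq\frac12$,
\[
|u(p',t)-u(p,t)|\leq C|\log r|^{-3}.
\]
\begin{proof}
We begin by setting up the envelope, with $Z$ and $B$ of radius $3$. Let $\beta$ be smooth and convex, with $\beta(x)=0$ for $x\leq0$ and $\beta(x)=x-1$ for large $x$. Put
\[
\rho_0=\beta\Big(\log\frac5{9-|w|^2}\Big),\qquad v=u-\rho_0,\qquad \psi=-M-\gl|w|^2-\rho_0,\qquad \rho=\rho_0+\gl(|w|-1)_+^2 .
\]
The function $\rho_0$ is convex and vanishes for $|w|\leq2$. Near $\del B$, with $d=9-|w|^2$, we have $(\rho_0)_{\eta\bar\eta}=|\eta|^2/d+|\langle\eta,w\rangle|^2/d^2$ and
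\[
\rho_0(w+\zeta\eta)=\rho_0(w)-\log\Big(1-2\Real\frac{\zeta\langle\eta,w\rangle}d-\frac{|\zeta|^2|\eta|^2}d\Big).
\]
So $v$ and $\psi$ are tame. Since $|w|^2-(|w|-1)_+^2$ is convex and $g_-\geq\gl$, the function $v+\rho$ is plurisuperharmonic in $w$. Both $v_t-F(v)$ and $\log\det(-\psi_{w\bw})-l\log\gl$ are at most $\log\det(\mathrm{Id}+\gl^{-1}(\rho_0)_{w\bw})$. This vanishes for $|w|\leq2$, and is at most $C(1+\rho_0)\leq K\rho$ elsewhere. Thus Proposition \ref{disc} applies, with $c=\gl$, at points where $|w|\leq1$. At such points $u-Cm\leq U_m\leq u$.

For $i=0,1,2,3$ let $\mathcal C_i=\overline{D_{1-i/6}}\times[\frac i6,1]$. For a large number $A$ let
\[
\gd_i=\max\left\{u(z',w,t)-u(z,w,t)-A|z'-z|^{1/2}\ :\ (z,w,t)\in\mathcal C_i,\ |z'|\leq2\right\}\in[0,2M].
\]
We claim that $\gd_{i+1}\leq C\gd_i/\log A$. We may assume $\gd_i>0$. Fix a smooth $\chi\geq0$ which vanishes on $\mathcal C_{i+1}$ and equals $1$ on the parabolic boundary of $\mathcal C_i$. Let $m=C_1\gd_i/\log A$, with $C_1$ to be chosen and $A$ so large that $m\leq\frac12$. The claim follows if
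\[
U_m(z',w,t)-u(z,w,t)-A|z'-z|^{1/2}-\gd_i\chi(z,w,t)\leq0
\]
for $(z,w,t)\in\mathcal C_i$ and $|z'|\leq2$. Suppose instead that this function has a positive maximum at $(z_0',z_0,w_0,t_0)$. As $U_m\leq u$, the point $(z_0,w_0,t_0)$ is not on the parabolic boundary, and $0<|z_0'-z_0|<1$ provided $A\geq2M$. From now on $g_\pm$ are evaluated at $(z_0,w_0,t_0)$.

Write $z_0'-z_0=r_0e$ with $r_0>0$ and $|e|=1$, and let
\[
\ell(\xi)=\frac{\Real g_+(\xi,\bar e)}{g_+(e,\bar e)},\qquad \mathcal R\xi=\xi-2\ell(\xi)e .
\]
Taking $z=z_0+\mathcal R(z'-z_0')$, we see that Proposition \ref{disc} applies at $(z_0',w_0,t_0)$ to
\[
\varphi(z',w,t)=(u+\gd_i\chi)\big(z_0+\mathcal R(z'-z_0'),w,t\big)+A\big(r_0+2\ell(z'-z_0')\big)^{1/2}.
\]
The map $\mathcal R$ is a real isometry of $g_+$, so it commutes with the Laplacian of $g_+$. Also $|\del\ell|^2_{g_+}=1/(4g_+(e,\bar e))$. Hence
\[
\log\det\varphi_{z'\bz'}-\log\det g_+\leq\tr(g_+^{-1}\varphi_{z'\bz'})-k\leq C\gd_i-\frac A{4\tr g_+}.
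\]
Next, $G\geq g_--C\gd_i$ and $G\geq\gl$ imply $g_-\leq(1+C\gd_i)G$, so $\log\det G\geq\log\det g_--C\gd_i$. Finally $\varphi_t\geq\log\det g_+-\log\det g_--C\gd_i$. Inserting these three inequalities in (\ref{discineq}) gives
\[
m\log\det g_++\frac A{8\tr g_+}\leq C(\gd_i+m).
\]
Since $g_+\geq\gl$ we have $\log\det g_+\geq\log\tr g_+-C$. As $m\leq1$ and $\log x+A/(8x)\geq\log(A/8)$, it follows that
\[
m\log A\leq C_2(\gd_i+m),
\]
with $C_2$ independent of $C_1$ and $A$. This is false if $C_1=4C_2$ and $\log A\geq2C_2$, and the claim is proved.

Thus $\gd_3\leq C(\log A)^{-3}$. For small $r$, taking $A=r^{-1/4}$ proves the lemma for points with the same $w$. Symmetry handles points with the same $z$, and the general case follows.
\end{proof}
\end{lemma}

The next estimate, and its use in bounding the gradient, follow the pattern of \cite{HMW} and \cite{DK}. Write $Q_r(p_0,t_0)=\{|p-p_0|\leq r\}\times[t_0-r^2,t_0]$.

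\begin{lemma}\label{hessgrad}
If $|\del u|\leq\Gamma$ on $Q_r(p_0,t_0)$, then $S(p_0,t_0)\leq C(n,\gl)\Gamma^2/r^2$.
\begin{proof}
By scaling assume $r=1$. Let $\chi=1-|p-p_0|^2+t-t_0$, so that $|\del\chi|_g$ and $|\Box\chi^2|$ are bounded. Consider the maximum of $\chi^2S+K|\del u|^2$ on $\{\chi\geq0,\ t\leq t_0\}$. It suffices to show that $\chi^2S\leq C\Gamma^2$ at a maximum point, and we may assume $\chi>0$ there. At this point
\[
\chi^2\del S=-2\chi S\del\chi-K\del|\del u|^2,\qquad \big|\del|\del u|^2\big|_g\leq\Gamma\sqrt{2E}.
\]
By Lemma \ref{evol} and $S\leq E$,
\[
0\leq S\,\Box\chi^2-2\Real\langle\del\chi^2,\del S\rangle_g-KE\leq C_1E+C_1K\frac{\Gamma\sqrt E}\chi-KE,
\]
with $C_1=C_1(n,\gl)$. Taking $K=2C_1$ gives $\chi^2S\leq\chi^2E\leq C\Gamma^2$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{lower}]
By scaling and covering we may work in the setting of this section. By Lemma \ref{hessgrad} and Theorem \ref{EK} it suffices to bound $|\del u|$ on $D_{1/4}\times[\frac34,1]$.

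Let $\Gamma=|\del u|(p,t)$ and $r=(\log\Gamma)^{-5/4}$, and suppose $Q_r(p,t)\subset D_{1/2}\times[\frac12,1]$. We claim that if $\Gamma$ is large, then $|\del u|>2\Gamma$ somewhere in $Q_r(p,t)$. If not, Lemma \ref{hessgrad} gives $|\Delta u|\leq4S\leq C\Gamma^2/r^2$ on $B_{r/2}(p)$ at time $t$. The gradient estimate for Poisson's equation on the ball of radius $h=\eps r^2/\Gamma$, together with Lemma \ref{modulus}, yields
\[
\Gamma\leq C\Big(\frac1h\osc_{B_h(p)}u+h\sup_{B_h(p)}|\Delta u|\Big)\leq C\Gamma\Big(\frac{(\log\Gamma)^{-1/2}}\eps+\eps\Big).
\]
This is impossible if we take $\eps$ small and then $\Gamma$ large.

Now suppose $|\del u|=\Gamma_0$ at some point of $D_{1/4}\times[\frac34,1]$. The sum $\sum_j(\log(2^j\Gamma_0))^{-5/4}$ tends to zero as $\Gamma_0\to\infty$. So if $\Gamma_0$ exceeds a controlled constant, the claim can be applied indefinitely without leaving $D_{1/2}\times[\frac12,1]$. This makes $|\del u|$ unbounded there, which is absurd.
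\end{proof}

\section{Estimates from Growth Bounds}\label{mainsec}

We prove Theorem \ref{main} by approximating $u$ with a global solution, to which Proposition \ref{disc} applies without any lower bound on $g$ entering the constants. We may assume $\gl\leq1\leq\gL$. Constants depend only on $n,\gl,\gL$.

\subsection{Periodic Solutions}

Let $\PP$ be the set of admissible functions on $\C^n$ of the form $a|z|^2-b|w|^2+f$, where $f$ is smooth and periodic with respect to some lattice. Call a solution $V$ on $\C^n\times[0,1]$ \emph{periodic} if $V(\cdot,0)\in\PP$ and $V-V(\cdot,0)$ is periodic for the same lattice. Its linearized operator has bounded coefficients, so the maximum principle holds on $\C^n$ for functions of quadratic growth. The next lemma is essentially a case of Streets' existence theorem on tori \cite{St}.

\begin{lemma}\label{existence}
Every $V_0\in\PP$ is the initial value of a periodic solution $V$, which depends smoothly on $V_0$ for a fixed lattice. If $V_0$ satisfies (\ref{trap}), then so does $V$, with $\gL$ replaced by $C(n,\gl,\gL)$.
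\begin{proof}
The equation for $V-V_0$ is strictly parabolic on a torus, which gives short time existence and smooth dependence. By Lemma \ref{evol} and the maximum principle, $\tr g^{-1}$ and $S$ stay bounded, and hence so does $V_t$. Theorem \ref{EK} then allows us to continue the solution. The last statement follows by comparison with the solutions $a|z|^2-b|w|^2+(k\log a-l\log b)t+\text{const}$.
\end{proof}
\end{lemma}

\begin{prop}\label{moment}
Let $V$ be a periodic solution satisfying (\ref{trap}), and let $h$ be the periodic solution of $\Box h=\tr g^{-1}$ with $h(\cdot,0)=0$. Then
\[
t\tr g^{-1}\leq h\leq C\jp^2 .
\]
Consequently, if $\Box f=0$, $f$ has quadratic growth and $|f(\cdot,0)|\leq\jp^2$, then $|f|\leq C\jp^2$.
\begin{proof}
The first inequality holds because $\Box(t\tr g^{-1}-h)\leq0$. The last statement follows from the second inequality, since $\Box(\jp^2+h)=0$. To prove the second inequality write $h=h_++h_-$, where $\Box h_\pm=\tr g_\pm^{-1}$ and $h_\pm(\cdot,0)=0$. By symmetry it suffices to bound $h_+$.

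Form the envelope on $Z\times B=\C^n$, with $v=V$, $\psi=-\gL(1+|w|^2)$, $\rho=0$ and $K=0$. By (\ref{trap}) and (\ref{Ubounds}),
\begin{align}\label{Vbounds}
V-2\gL m\jp^2\leq U_m\leq V-\gl m|z|^2 .
\end{align}
For $\eps>0$ let
\[
\phi=\gl|z|^2+\tfrac\gl2h_+-C_1t-\eps\big(|p|^2+t\sup\tr g^{-1}\big),\qquad\text{so that}\qquad \Box\phi\leq-\tfrac\gl2\tr g_+^{-1}-C_1 .
\]
Let $\varphi=V-m\phi$. For small $m$ this function is admissible, and $\varphi_t-F(\varphi)=-m\Box\phi+O(m^2)$ uniformly on $\C^n\times[0,1]$. Here the implied constant may depend on $V$.

By (\ref{Vbounds}), $U_m-\varphi$ is nonpositive at $t=0$ and outside a compact set. If it had a positive maximum, (\ref{discineq}) would give $\varphi_t-F(\varphi)\leq-m\log\det\varphi_{z\bz}+Cm$ there. Dividing by $m$,
\[
C_1+\tfrac\gl2\tr g_+^{-1}+\log\det g_+\leq C+O(m).
\]
Since $\gl/(2x)+\log x\geq\log(\gl/2)$, this is false if $C_1=C_1(n,\gl,\gL)$ is large and $m$ is small. Hence $U_m\leq\varphi$, and (\ref{Vbounds}) gives $\phi\leq2\gL\jp^2$. Now let $\eps\to0$.
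\end{proof}
\end{prop}

\subsection{Approximation}

The hypothesis (\ref{trap}) lets $u$ differ from a global solution by as much as $C\jp^2$, which is exactly the growth of our barrier. We get past this borderline by spreading the comparison over many scales. The function $2R\jp-R^2$ used for this is borrowed from the proof of Doob's $L^2$ maximal inequality.

\begin{prop}\label{approx}
For each $\gd\in(0,1)$ there is $R=R(n,\gl,\gL,\gd)$ with the following property. If $u$ is a solution on $\overline{D_R}\times[0,1]$ satisfying (\ref{trap}), then there is a periodic solution $V$ with
\[
|u-V|\leq C\gd\quad\text{on }\{\jp\leq2\}\times[0,1].
\]
Moreover $V$ satisfies (\ref{trap}) with $\gL$ replaced by $C$, and $C$ does not depend on $\gd$.
\begin{proof}
Lemma \ref{extension} gives $V_0\in\PP$ with $|V_0-u(\cdot,0)|\leq\gd$ on $D_{R/4}$. After increasing $\gL$ by a fixed factor, $V_0$ satisfies (\ref{trap}) on $\C^n$. Let $\psi=\frac\gl2|z|^2-2\gL(1+|w|^2)$, so that
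\begin{align}\label{gap}
u-\psi\geq\tfrac\gl2\jp^2,\qquad \tfrac\gl2\jp^2\leq V_0-\psi\leq3\gL\jp^2 .
\end{align}
For $s\in[0,1]$ let $V^s$ be the periodic solution with initial value $(1-s)V_0+s\psi$, and put $V=V^0$. By Lemma \ref{existence} these solutions satisfy (\ref{trap}) with uniform constants. Since $\del_sV^s$ solves the equation linearized at $V^s$, Proposition \ref{moment} gives
\begin{align}\label{ds}
|\del_sV^s|\leq A\jp^2,\qquad A=A(n,\gl,\gL).
\end{align}
Also $V^1=\psi+tF(\psi)\leq\psi$.

Choose an integer $N$ such that $b:=4A/N\leq\gl\gd/2$, and take $R=2^{N+4}$. For $0\leq j\leq N$ let $s_j=\gd+j(1-\gd)/N$, and with $R_j=2^j$ set
\[
Y_j=V^{s_j}-u+b\left(2R_j\jp-R_j^2\right).
\]
We show by downward induction that $Y_j\leq\gd$ on $\{\jp\leq R_{j+1}\}\times[0,1]$. Note that $2R_j\jp-R_j^2\leq\jp^2$. Hence (\ref{gap}) gives $Y_N\leq0$, and also $Y_j\leq\gd$ at $t=0$ for every $j$. Where $\jp=R_{j+1}$, (\ref{ds}) gives
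\[
Y_j-Y_{j+1}\leq\frac ANR_{j+1}^2-b(R_{j+1}-R_j)^2=0 .
\]
So by the inductive hypothesis $Y_j\leq\gd$ on the parabolic boundary. The admissible functions form a convex set, so $V^{s_j}-u$ solves a linear parabolic equation with no lower order terms. As $\jp$ is convex, $Y_j$ is a subsolution of this equation, and the maximum principle completes the induction.

For $j=0$ we get $u\geq V^\gd-\gd\geq V-(4A+1)\gd$ on $\{\jp\leq2\}$. Symmetry, with the same $V_0$, gives the opposite inequality.
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be given by Proposition \ref{approx}. By Proposition \ref{moment}, $g(V)\geq c$ on $D_3\times[\frac18,1]$. Theorem \ref{lower} then bounds all derivatives of $V$ on $D_2\times[\frac14,1]$. These bounds do not depend on $\gd$.

Let $\kappa\in(0,c/4)$ be a lower bound for $g(u)$ on $\overline{D_R}\times[0,1]$. Define $F_\kappa$ on all real symmetric matrices by replacing the logarithm of each eigenvalue $x$ of $g_\pm$ with $\log\max(x,\kappa)$. Then $u-V$ solves an equation as in Theorem \ref{perturb}, with
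\[
\mathcal F(H,p,t)=F_\kappa(D^2V+H)-F_\kappa(D^2V).
\]
For $|H|\leq\eps$, with $\eps$ a small controlled constant, $\mathcal F$ does not depend on $\kappa$, and it has controlled ellipticity and $C^2$ norm. Now fix $\gd=\gd(n,\gl,\gL)$ small, which determines $R$. Theorem \ref{perturb}, applied on cylinders of a fixed small radius, gives $g(u)\geq c/2$ on $\{|p|\leq\frac32\}\times[\frac38,1]$. Theorem \ref{lower} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{liouville}]
For $r\geq1$ the solution $r^{-2}u(rp,r^2(t-1))$ satisfies (\ref{trap}) with constants $\gl$ and $2\gL$. By Theorem \ref{main}, $|D^3u|\leq C/r$ and $|D^2u_t|\leq C/r^2$ on $D_r\times[-r^2/2,0]$. Letting $r\to\infty$ shows that $D^2u$ is constant, and then so is $u_t=F(u)$.
\end{proof}

\begin{rmk}\label{example}
Let $f$ be real analytic on $\R$, with $f(0)=f'(0)=0$ and $1\leq f''\leq2$. By the Cauchy-Kovalevskaya theorem, the problem
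\[
v_{yy}=-(v_{x_1x_1}v_{x_2x_2}-v_{x_1x_2}^2),\qquad v|_{y=0}=f(x_1)+\tfrac12x_2^2,\qquad v_y|_{y=0}=0
\]
has a solution near the segment $\{|x_1|\leq2,\ x_2=y=0\}$. On the segment its Hessian is diagonal, with entries $f'',1,-f''$. So for small $\eps$, $u=v(x_1,\eps x_2,\eps y)$ is an admissible solution of (\ref{elliptic}) on $D_2$. Its $C^{1,1}$ norm is bounded independently of $f$, while $u_{x_1x_1}(x_1,0,0)=f''(x_1)$ can oscillate arbitrarily fast. Adding quadratics in further variables and complexifying, we see that for $k\geq2$ and $l\geq1$ none of the four equations has a $C^{2,\alpha}$ estimate in terms of the $C^{1,1}$ norm alone.
\end{rmk}

\section{Pogorelov Type Estimates}\label{pogsec}
\subsection{Real Case}

In this subsection $\LL=g^{ab}\del_a\del_b$. The argument for part (1) is in the style of Pogorelov, and of Cheng and Yau \cite{CY}. The formula for $\LL W$ also appears in \cite{Jor}.

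\begin{proof}[Proof of Theorem \ref{real}]
(1) Let $\phi=x\cdot u_x-y\cdot u_y$. Convexity in $x$ and concavity in $y$ give
\[
\phi\geq u(x,0)-u(0,y),\qquad u(x,0)\geq0\geq u(0,y),
\]
and also $|Du|\leq CM$ on $D_1$. Hence $0\leq\phi\leq CM(|x|+|y|)$ in $D_1$, and $\phi\geq\gd$ on $\del D_1$. Since $\LL u_a=0$ we have $\LL\phi=2n$.

Let $W=|\nabla y_i|_g^2$, a diagonal entry of $g_-^{-1}$. We use the real form of (\ref{square}), with $\xi=0$ and $\zeta=e_i$. At a given point choose $X$ and coordinates as in Lemma \ref{evol}. Then $|X|^2=W$, $\nabla W=(D^2u_X)X$, and
\[
\LL W=|u_{Xxx}|^2-|u_{Xyy}|^2+2|u_{Xyx}|^2+2|u_{Xyy}|^2=|D^2u_X|^2 .
\]
The matrix $D^2u_X$ is trace free because $\LL u_X=0$. Therefore $|\nabla W|^2\leq\frac{n-1}nW\LL W$, and so
\[
\LL\log W\geq\tfrac1n|\nabla\log W|_g^2 .
\]
Let $\chi=\gd-\phi$. The function $\log W+2n\log\chi+y_i^2/4$ has an interior maximum in $D_1\cap\{\chi>0\}$. Its gradient vanishes there, which gives $2n|\nabla\log\chi|_g^2\leq\frac1n|\nabla\log W|_g^2+\frac14W$. Thus at the maximum,
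\[
0\geq\frac1n|\nabla\log W|_g^2-\frac{4n^2}\chi-2n|\nabla\log\chi|_g^2+\frac W2\geq\frac W4-\frac{4n^2}\chi .
\]
It follows that $\chi^{2n}W\leq C(n)\gd^{2n-1}$ on $D_1\cap\{\chi>0\}$. By symmetry, $g\geq c(n)\gd$ on $D_1\cap\{\phi\leq\gd/2\}$. This set contains $D_{2r}$ for some $r=r(n,M,\gd)$, and Theorem \ref{lower} applies.

(2) Give $\R^n\times\R^n$ the quadratic form $(a;b)\mapsto a\cdot b$, of signature $(n,n)$, and consider
\[
\Sigma=\{(x,u_y\,;\,u_x,-y)\ :\ (x,y)\in\R^n\}.
\]
This is a graph over $(x,y)$, so it is closed in the Euclidean topology. The induced metric is $dx\cdot du_x-du_y\cdot dy=g$, so $\Sigma$ is spacelike. By the equation, $\sqrt{\det g}=\det g_+=\det g_-$. Hence $\sqrt{\det g}\,g^{-1}$ is the direct sum of the cofactor matrices of $g_+$ and $g_-$, which are divergence free. So the Laplace-Beltrami operator of $\Sigma$ is $\LL$. It annihilates all the ambient coordinates, and $\Sigma$ has zero mean curvature.

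Jost and Xin \cite[Theorem 4.2]{JX} proved that a spacelike $n$-dimensional submanifold of this space with zero mean curvature, closed in the Euclidean topology, is an affine subspace. Thus $Du$ is affine. For $l=0$ this deduction is already in \cite{JX}.
\end{proof}

\subsection{Complex Case with $l=0$}

Let $u$ be as in Theorem \ref{pogorelov}, and let $u_r(z)=\int u(z+ry)\,d\nu(y)$, where $\nu$ is normalized Lebesgue measure on the unit ball. By Green's formula,
\begin{align}\label{green}
u_r(z)-u(z)=r^2\int\tr g(z+ry)\,\kappa(y)\,d\nu(y)
\end{align}
for a fixed positive integrable function $\kappa$. As $\tr g\geq n$, this is at least $cr^2$, and $\del_ru_r>0$. So away from $\del\Omega$, and for small $s>0$, there is a unique smooth function $r_s(z)\leq C\sqrt s$ such that
\[
u_{r_s(z)}(z)-u(z)=s .
\]
Set $f_s=\log(s/r_s^2)$. As $s\to0$ this tends to $\log\tr g$ plus a constant, but for fixed $s$ it is bounded in terms of the H\"older norm of $u$. The point is that it remains a subsolution. The idea of averaging with a variable radius comes from the regularization method of Kiselman and Demailly (see \cite{BD}).

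\begin{lemma}\label{radius}
We have $\LL f_s\geq0$.
\begin{proof}
The function $U(z,\zeta)=\int u(z+e^\zeta y)\,d\nu(y)$ depends only on $z$ and $\Real\zeta$. Fix $z_0$, and let $h$ be a complex affine function such that $\Real h$ agrees with $\log r_s$ to first order at $z_0$. The holomorphic map $z\mapsto z+e^{h(z)}y$ has Jacobian determinant $1+a\cdot y$ at $z_0$, where $a=\del e^h(z_0)$. Since $\det g\equiv1$, the arithmetic-geometric mean inequality gives, at $z_0$,
\[
\LL\big[U(z,h(z))\big]\geq n\int|1+a\cdot y|^{2/n}d\nu(y)\geq n .
\]
The last step is the mean value inequality. On the other hand $U(z,\log r_s)=u+s$, so at $z_0$,
\[
n=\LL\big[U(z,h(z))\big]+(r\del_ru_r)\big|_{r=r_s}\,\LL\log r_s .
\]
Hence $\LL\log r_s\leq0$.
\end{proof}
\end{lemma}

We use the interior Calabi estimate with polynomial dependence \cite[Theorem 1.1]{ShW}: if $\det g=1$ and $K^{-1}\leq g\leq K$ on a ball of radius $\varrho$, then $|Dg|\leq C(n)K^{C(n)}/\varrho$ on the concentric ball of half the radius. It has the following consequence, for some $q=q(n)\geq1$ and $c=c(n)>0$:
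\begin{align}\label{calabi}
\text{if }\tr g(z_0)=K\text{ and }\tr g\leq2K\text{ on }B_{1/K}(z_0),\text{ then }\tr g\geq K/2\text{ on }B_{cK^{-q}}(z_0).
\end{align}
We use this to pass from a nearly $C^{1,1}$ bound to a Laplacian bound. A regularity result of this type was proved by Li, Li and Zhang \cite{LLZ}.

\begin{proof}[Proof of Theorem \ref{pogorelov}]
Constants depend on the data in the statement. Let $M=[u]_{C^{0,\gamma}}$ and $\Omega_a=\{u<-a\}$. Points of $\Omega_{a+\eps}$ have distance at least $(\eps/M)^{1/\gamma}$ from $\del\Omega_a$. Take $s$ small, and put $N=\log(1/s)$. Since $s\leq Mr_s^\gamma$, we have $f_s\leq C_0N$ on $\overline{\Omega_{\gd/2}}$.

Integrating by parts against a cutoff function gives $\int_{\Omega_{\gd/4}}\tr g\leq C$. So by (\ref{green}), $\int_{\Omega_{\gd/2}}(u_r-u)\leq Cr^2$ for small $r$. Now $f_s>T$ exactly where $u_r-u>s$ for $r^2=se^{-T}$. Therefore
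\begin{align}\label{tail}
|\{f_s>T\}\cap\Omega_{\gd/2}|\leq Ce^{-T}\qquad(T\geq0).
\end{align}

Let $A=2C_0/\gd$, and fix $\eps\in(0,\gd/4)$ with $(2+3A)\eps\leq1/(4q)$. We claim that for $b\geq\gd$, a bound for $\tr g$ on $\Omega_b$ implies a bound on $\Omega_{b-\eps}$. Since $\Omega_b$ is empty for $b\geq M(\diam\Omega)^\gamma$, a controlled number of such steps bounds $\tr g$ on $\Omega_\gd$. As $\det g=1$ and $\gd$ is arbitrary, Theorem \ref{EK} then gives the result.

To prove the claim, we let constants and the smallness of $s$ depend also on the bound on $\Omega_b$. By (\ref{green}), $f_s\leq C\leq\eps N$ on $\{u\leq-b-\eps\}$. On the set $\{-b-\eps<u<-\gd/2\}$ consider
\[
Y=f_s-\eps N-AN(u+b+\eps).
\]
Then $Y\leq0$ on the boundary, and $\LL Y\geq-nAN$ by Lemma \ref{radius}. By (\ref{tail}), $|\{Y>0\}|\leq Ce^{-\eps N}$. The real coefficient matrix of $\LL$ has constant determinant, so the Alexandrov-Bakelman-Pucci estimate \cite[Theorem 9.1]{GT} on $\{Y>0\}$ gives $Y\leq CNe^{-\eps N/(2n)}\leq\eps N$. Hence, for all $s$ below a controlled threshold $s_0$,
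\begin{align}\label{almost}
f_s\leq(2+3A)\eps N\leq\frac1{4q}\log\frac1s\quad\text{on }\Omega_{b-2\eps}.
\end{align}

Now let $z_1\in\Omega_{b-\eps}$ and $d=(\eps/M)^{1/\gamma}$, so that $\overline{B_d(z_1)}\subset\Omega_{b-2\eps}$. Let $z_0$ maximize $(d-|z-z_1|)\tr g$ on this ball, and put $K=\tr g(z_0)\geq\tr g(z_1)$. If the maximum is at most $2$, then $\tr g(z_1)\leq2/d$. Otherwise (\ref{calabi}) applies at $z_0$. Let $r=cK^{-q}$ and $s=u_r(z_0)-u(z_0)$, so that $c'Kr^2\leq s\leq Mr^\gamma$. Either $s\geq s_0$, which bounds $K$, or (\ref{almost}) gives
\[
\log(c'K)\leq f_s(z_0)\leq\frac1{4q}\log\frac1s\leq\frac12\log K+C,
\]
which again bounds $K$. This proves the claim.
\end{proof}

\section{Appendix: Extension of Admissible Functions}\label{appsec}

Cutting off $u$ would require a gradient bound in order to preserve (\ref{trap}). We use maxima and minima instead, and restore admissibility by taking envelopes.

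\begin{lemma}\label{extension}
Let $R\geq1$, and let $u_0$ be admissible on $\overline{D_R}$ and satisfy (\ref{trap}). For each $\gd>0$ there is $V_0\in\PP$ with $|V_0-u_0|\leq\gd$ on $D_{R/4}$, which satisfies (\ref{trap}) on $\C^n$ with $\gL$ replaced by $C\gL$. Here $C$ is an absolute constant.
\begin{proof}
Let $M=2\gL R^2$, so that $|u_0|\leq M$, and put
\[
q(z)=8\gL\left(|z|^2-\tfrac12R^2\right),\qquad \tilde q(w)=24\gL\left(|w|^2-\tfrac12R^2\right).
\]
Periodic extensions below have period $4R$ in each real coordinate.

\emph{Extension in $z$.} Let $u_1=\max(u_0,q)$. Then $0\leq u_1-q\leq3M$. Also $u_1=u_0$ for $|z|\leq R/2$, and $u_1=q$ for $|z|^2\geq\frac34R^2$. Extend $u_1-q$ by zero and then periodically in $z$. The resulting function $u_1$ on $\C^k\times\{|w|<R\}$ is continuous and plurisubharmonic in $z$. Let
\[
T\phi(z,w)=\sup_\eta\int_{\tau\in\T}\phi(z,w+\tau\eta),
\]
where the supremum is over circles contained in $\{|w|<R\}$. The functions $T^ju_1$ are lower semicontinuous and increase to a limit $u_2$, which is plurisuperharmonic in $w$. The operator $T$ preserves plurisubharmonicity in $z$, as well as the bounds, the periodicity and the Lipschitz constant in $z$ of $u_1-q$. It does not change slices which are already plurisuperharmonic in $w$. So $u_2=u_0$ for $|z|\leq R/2$.

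\emph{Extension in $w$.} Let $u_3=\min(u_2,q-\tilde q)$. Then $-6M\leq u_3-q+\tilde q\leq0$. Also $u_3=u_2$ for $|w|\leq R/2$, and $u_3=q-\tilde q$ for $|w|^2\geq\frac12R^2$. Extend $u_3-q+\tilde q$ by zero and then periodically in $w$, so that $u_3$ is plurisuperharmonic in $w$ on $\C^n$. Let $u_4$ be the decreasing limit of the iterates of $u_3$ under
\[
T'\phi(z,w)=\inf_{\xi\in\C^k}\int_{\tau\in\T}\phi(z+\tau\xi,w).
\]
The Lipschitz bound in $z$ persists, so $\xi$ may be taken in a countable dense set and $u_4$ is Borel. It satisfies the sub-mean value inequality on circles in $z$, and the super-mean value inequality on circles in $w$. The function $u_4-q+\tilde q$ is periodic and takes values in $[-6M,0]$. Finally $u_4=u_2$ for $|w|\leq R/2$, so $u_4=u_0$ on $D_{R/2}$.

\emph{Growth.} If $|w|\leq R/2$, then $u_4\geq u_1$. This is at least $u_0$ for $|z|\leq R$, and at least $q\geq\gl|z|^2$ for $|z|\geq R$. If $|w|\geq R/2$, then $u_4\geq q-\tilde q-6M\geq\gl|z|^2-C\gL|w|^2$. Similarly, if $|z|\leq R/2$, then $u_4\leq u_0$ for $|w|<R$, and $u_4\leq q-\tilde q\leq-\gl|w|^2$ for $|w|\geq R$. If $|z|\geq R/2$, then $u_4\leq q-\tilde q\leq C\gL|z|^2-\gl|w|^2$. So $u_4$ satisfies (\ref{trap}) with $C\gL$ in place of $\gL$.

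To obtain $V_0$, convolve $u_4$ with a radial mollifier of radius $\eps$ and add $\eps(|z|^2-|w|^2)$, with $\eps$ sufficiently small.
\end{proof}
\end{lemma}

\end{document}
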